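\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsfonts, mathtools}
\usepackage{enumitem}
\usepackage{thmtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\usepackage{hyperref}
\usepackage[noabbrev,capitalise,nameinlink]{cleveref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}

\title{Non-averaging and non-dividing sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of integers is non-averaging if none of its elements is the average of two or more of the others. Bosznay constructed non-averaging subsets of $\{1,\ldots,n\}$ of size $\Omega(n^{1/4})$, and Pham and Zakharov proved the upper bound $n^{1/4+o(1)}$. We prove the upper bound $O(n^{1/4})$, which determines the order of magnitude in this problem of Erd\H{o}s and Straus. We also show that the largest subset of $\{1,\ldots,n\}$ in which no element divides the sum of two or more of the others has size $\Theta(n^{1/5})$, answering a question of Erd\H{o}s. Both results follow from a bound, sharp up to constants for every $d$, on non-dividing subsets of $\mathbb{Z}^d$.
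\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two problems of Erd\H{o}s and Straus}
A finite set $A\subseteq\ZZ^d$ is \emph{non-averaging} if no $a\in A$ is the average of two or more distinct elements of $A\setminus\{a\}$. Let $h(n)$ be the largest size of a non-averaging subset of $[n]:=\{1,\ldots,n\}$. The problem of estimating $h(n)$ goes back to Straus~\cite{Str71} and to Erd\H{o}s and Straus~\cite{ES70}, who showed that $h(n)\ll n^{2/3}$. Abbott (see~\cite{Abb80}) found the first polynomial lower bounds. Bosznay~\cite{Bos89} then showed that $h(n)\gg n^{1/4}$ by observing that
\begin{equation}\label{eq:bosznay}
\left\{iq^3+i(i+1)/2: 1\leq i\leq q-1\right\}\subseteq[q^4]
\end{equation}
is non-averaging.

The upper bound was lowered to $O(\sqrt{n\log n})$ by Erd\H{o}s and S\'ark\"ozy~\cite{ES90}. Conlon, Fox, and Pham improved it to $O(\sqrt n)$ in~\cite{CFP21} and to $n^{\sqrt2-1+o(1)}$ in~\cite{CFP23}, where they also suggested that Bosznay's bound is tight. The best previous result is the theorem of Pham and Zakharov~\cite{PZ24} that $h(n)=n^{1/4+o(1)}$; they raised the problem of making this estimate more precise. One obstacle is that there are two competing constructions of order $n^{1/4}$. The set \eqref{eq:bosznay} is a projection of a convex curve in $\ZZ^2$, and one does equally well by projecting a convex surface in $\ZZ^3$. An upper bound of order $n^{1/4}$ must rule out any unbounded gain from mixing these constructions at many scales.

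Straus's problem grew out of an earlier question of Erd\H{o}s. A set of positive integers is \emph{non-dividing} if none of its elements divides the sum of two or more distinct other elements. Erd\H{o}s asked for the largest size $g(n)$ of a non-dividing subset of $[n]$; see \cite{Str71,Abb80,ELRSS99} and \cite[Problem 131]{Blo}. It is known that $g(n)\gg n^{1/5}$. Indeed, if $A$ is the set \eqref{eq:bosznay}, then $q^5+A$ is non-dividing: for $a\in A$ and nonempty $S\subseteq A\setminus\{a\}$ we have
$$\sum_{b\in S}(q^5+b)\equiv\sum_{b\in S}(b-a)\pmod{q^5+a},$$
and the right-hand side is nonzero and smaller than $q^5$ in absolute value. Since non-dividing sets are non-averaging, \cite{PZ24} gives $g(n)\leq n^{1/4+o(1)}$.

\subsection{Main results}
We show that both constructions are optimal up to constant factors.

\begin{theorem}\label{thm:averaging}
Every non-averaging subset of $[n]$ has size $O(n^{1/4})$. Hence $h(n)\asymp n^{1/4}$.
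\end{theorem}

\begin{theorem}\label{thm:dividing}
Every non-dividing subset of $[n]$ has size $O(n^{1/5})$. Hence $g(n)\asymp n^{1/5}$.
\end{theorem}

Some authors also forbid an element of a non-dividing set from dividing a single other element. The construction above has this stronger property, so \cref{thm:dividing} holds under either convention.\footnote{We recall an informal announcement, in connection with \cite[Problem 131]{Blo}, of the bound $n^{1/5+o(1)}$, obtained by running the Pham--Zakharov argument after a projective normalization. We have no precise reference for it and do not use it, but we claim no priority for the exponent $1/5$ or for the projective point of view.}

Both theorems come from one statement about lattice points. Call a finite set $B\subseteq\ZZ^d\setminus\{0\}$ \emph{non-dividing} if, for each $a\in B$, no sum of two or more distinct elements of $B\setminus\{a\}$ lies in $\ZZ a$. Put
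$$P(B):=\conv(B\cup-B)\quad\text{and}\quad L(B):=|P(B)\cap\ZZ^d|,$$
and define the exponents
$$\beta_1:=5,\qquad \beta_2:=4,\qquad \beta_d:=\frac{d}{d-2}\quad\text{for }d\geq3.$$

\begin{theorem}\label{thm:main}
Let $d$ be a positive integer. Every nonempty non-dividing set $B\subseteq\ZZ^d$ satisfies $L(B)\gg_d|B|^{\beta_d}$.
\end{theorem}

The case $d=1$ gives \cref{thm:dividing}. If $A\subseteq\ZZ^d$ is non-averaging, then $A\times\{1\}\subseteq\ZZ^{d+1}$ is non-dividing, so the case $d=2$ gives \cref{thm:averaging}. In the same way, for each $d\geq2$, a non-averaging subset of an axis-parallel box of $V$ points in $\ZZ^d$ has size
\begin{equation}\label{eq:box}
O_d\big(V^{(d-1)/(d+1)}\big).
\end{equation}
This removes the factor $V^{o(1)}$ from \cite[Theorem 2]{PZ24}. For sets in convex position, \eqref{eq:box} is a classical bound of Andrews~\cite{And63}. \cref{thm:main} is sharp for every $d$: use the examples above for $d\leq2$, and the sets $\{(x,|x|^2,1):x\in[q]^{d-2}\}$ for $d\geq3$.

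Our starting point is the ``rank-collapse'' method of Carpenter, Defant, and Kravitz~\cite{CDK26}, who characterized, up to constants, the $n$-element sets with $O(n^2)$ subset sums. They lift such a set to a lattice of uncontrolled bounded rank and arrange for the lift to be robustly full-dimensional, so that its subset sums expand in every direction. They then eliminate the superfluous dimensions by applying the geometry of numbers to the kernel of the projection. What matters for us is that this last step costs only a constant factor. We do not use their theorems, but we adapt their scheme to a setting where the subset sums are required to avoid a subgroup rather than to be few. The rank then collapses to one more than the original dimension (\cref{prop:lift}).

The initial lift comes from a structure theorem of Conlon, Fox, and Pham~\cite{CFP23}, which is our only non-classical input. The plan of showing that a large set is nearly in convex position and then passing to a smaller region is due to Pham and Zakharov~\cite{PZ24}. The main new feature of our iteration is that its losses are summable over all scales.

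\subsection{Notation and terminology}
The expressions $X\ll Y$ and $X=O(Y)$ mean that $|X|\leq CY$ for a constant $C$, and $X\asymp Y$ means that $X\ll Y\ll X$. From now on, implied constants may depend on the dimension $d$. The set of subset sums of $X$ is $\FS(X)$, and $u_+:=\max\{u,0\}$. Intervals $[a,b]$ are real intervals. A \emph{convex body} is compact with nonempty interior, and it is \emph{symmetric} if it equals its negative. Subspaces and spans are linear. For a subset $B$ of an arbitrary lattice $\Lambda$, we define the non-dividing property as above and put $L_\Lambda(B):=|P(B)\cap\Lambda|$.

If $\Lambda\subseteq\RR^r$ is a lattice and $P$ is a symmetric convex body such that $P\cap\Lambda$ spans $\RR^r$, then
\begin{equation}\label{eq:volume}
|P\cap\Lambda|\asymp_r\frac{\vol(P)}{\covol(\Lambda)}.
\end{equation}
The upper bound is \cite[Lemma 3.26]{TV06}, and the lower bound follows by averaging over translates of $P/2$ and taking differences.

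\subsection{Outline}
\cref{sec:lift} contains the rank-collapse argument. In \cref{sec:extremal} we reduce \cref{thm:main} to a comparison between dimensions $d$ and $d+1$, study the sets that are nearly extremal, and prove the comparison for $d\leq2$. \cref{sec:iteration} proves it for $d\geq3$. Some open problems appear in \cref{sec:open}.

\section{Gaining one dimension}\label{sec:lift}

This section shows that a non-dividing set which is far from being in convex position is, apart from a few elements, the projection of a very thin set in one more dimension.

Let $B\subseteq\RR^d$ be finite. Say that $a\in B$ is \emph{$\delta$-central} if every linear functional $u$ with $u(a)=0$ satisfies
$$\sum_{b\in B}u(b)_+\geq\delta|B|\cdot\|u\|,\quad\text{where }\|u\|:=\max_{b\in B}|u(b)|.$$

\begin{proposition}\label{prop:lift}
Let $t$ be sufficiently large in terms of $d$. Let $B\subseteq\ZZ^d$ be a $t$-element non-dividing set that spans $\RR^d$ and has $L(B)\leq t^6$. Suppose that $B$ has a $\delta$-central element, where $t^{-1/4}\leq\delta\leq1$. Then there are a subset $B^\circ\subseteq B$ of size at least $t-t^{1/2}$, a lattice $\Lambda\subseteq\RR^{d+1}$ of covolume at least $1$, and reals $(y_b)_{b\in B^\circ}$ such that:
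\begin{itemize}
\item the points $(b,y_b)$ lie in $\Lambda$ and span $\RR^{d+1}$;
\item we have $\sum_{b\in B^\circ}|y_b|\ll\delta^{-1}$ and $\max_{b\in B^\circ}|y_b|\leq t^{-1/10}$.
\end{itemize}
\end{proposition}

The bound on $\sum|y_b|$ has no logarithmic loss. We achieve this by applying the structure theorem only to sums of about $t^{1/10}$ elements. The resulting lift may have large rank, but we will collapse the rank afterward.

\subsection{Finding a robust lift}
A \emph{homogeneous generalized arithmetic progression} of rank $r$ is a set $Q=\{\sum_{j=1}^rx_jq_j:x_j\in[a_j,b_j]\cap\ZZ\}$. It is \emph{proper} if these sums are distinct. For $\lambda>0$, the progression $\lambda Q$ is obtained by replacing each $[a_j,b_j]$ with $[\lambda a_j,\lambda b_j]$.

\begin{theorem}[{Conlon--Fox--Pham \cite[Theorem 1.5]{CFP23}}]\label{thm:CFP}
For all $\alpha>1$ and $0<\eta<1$, there are $c,r_0>0$ with the following property. Let $X\subseteq[N]$ be an $m$-element set with $N\leq m^\alpha$, and let $m^\eta\leq s\leq cm/\log m$. Then there are sets $X'\subseteq\widehat X\subseteq X$, with $|X'|\leq s$ and $|X\setminus\widehat X|\leq c^{-1}s\log m$, and a proper homogeneous generalized arithmetic progression $Q\supseteq\widehat X\cup\{0\}$ of rank at most $r_0$, such that $csQ$ is proper and $\FS(X')$ contains a translate of $csQ$.
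\end{theorem}

We need a version in $\ZZ^d$ (compare~\cite{PZ24}) in which the elements outside $X'$ are also spread out in every direction of the progression. We obtain this by applying \cref{thm:CFP} repeatedly.

\begin{lemma}\label{lem:model}
Let $t$ be sufficiently large in terms of $d$, and put $s:=\lceil t^{1/10}\rceil$. Let $X\subseteq[-t^7,t^7]^d\cap\ZZ^d$ be a $(t-1)$-element set with $X\cap-X=\emptyset$. Then there are a positive integer $r\ll1$, a homomorphism $\pi\colon\ZZ^r\to\ZZ^d$, a box $R=\prod_{j=1}^r[-n_j,n_j]$ with positive integers $n_j$, a point $z\in2sR\cap\ZZ^r$, a subset $Y\subseteq X$ with $|Y|\geq t-t^{1/2}$, and lifts $\widetilde x\in R\cap\pi^{-1}(x)$ of the elements $x\in Y$, such that the following hold.
\begin{enumerate}
\item For each $w\in rR\cap\ZZ^r$, the point $\pi(z+w)$ is a sum of two or more distinct elements of $X\setminus Y$.
\item The zonotope $Z:=\sum_{x\in Y}[-\frac12,\frac12]\widetilde x$ contains $t^{3/10}sR$.
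\end{enumerate}
\end{lemma}

\begin{proof}
Define $\psi\colon\ZZ^d\to\ZZ$ by $\psi(x):=\sum_jx_jt^{9(j-1)}$. Its kernel contains no nonzero vector with $\|x\|_\infty<t^9$. In particular, the numbers $|\psi(x)|$ for $x\in X$ are distinct elements of $[t^{9d}]$.

Put $X_1:=X$. Given $X_i\subseteq X$ of size at least $t/2$, apply \cref{thm:CFP} to $\{|\psi(x)|:x\in X_i\}$ with $\alpha=10d$ and $\eta=1/10$. Let $X_i'\subseteq\widehat X_i\subseteq X_i$ correspond to the resulting subsets, and let $Q_i$ be the resulting progression. After discarding sides of length $1$, we can write $Q_i-Q_i=\rho_i(R_i\cap\ZZ^{r_i})$, where $\rho_i\colon\ZZ^{r_i}\to\ZZ$ is the homomorphism given by the differences of $Q_i$ and $R_i$ is a box as in the statement. Changing signs of elements only translates their set of subset sums. Hence, with $c':=c/4$:
\begin{itemize}
\item $\psi(\widehat X_i)\subseteq\rho_i(R_i\cap\ZZ^{r_i})$;
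\item $\rho_i$ is injective on $c'sR_i\cap\ZZ^{r_i}$, and $\psi(\FS(X_i'))$ contains a translate of the image.
\end{itemize}
Reserve two elements of $\widehat X_i\setminus X_i'$, and let $X_{i+1}$ consist of the other elements of $\widehat X_i\setminus X_i'$.

Put $M:=\lceil t^{1/3}\rceil$. We always have $|\FS(X_i')|\leq t^{8d}$. So, within $O(M\log t)$ steps, we find indices $i_0<i_1<\cdots<i_M$ for which the numbers $|\FS(X'_{i_j})|$ are within a factor of $2$ of one another. These steps remove only $O(Ms\log^2t)=o(t^{1/2})$ elements, so all of them can be carried out. Set $r:=r_{i_0}$, $R:=R_{i_0}$, $\rho:=\rho_{i_0}$, $X':=X'_{i_0}$, and $Y:=X_{i_0+1}$. For each $x\in\widehat X_{i_0}$, choose $\widetilde x\in R\cap\ZZ^r$ with $\rho(\widetilde x)=\psi(x)$.

We next construct $\pi$. By the second property above, there is a map $\varphi\colon c'sR\cap\ZZ^r\to\FS(X')$ such that $\psi\circ\varphi-\rho$ is constant. The vectors
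$$\varphi(w+e_j)-\varphi(w)-\varphi(e_j)+\varphi(0)\quad\text{and}\quad x-\varphi(\widetilde x)+\varphi(0),$$
whenever they are defined, lie in $\ker\psi$ and have coordinates at most $4st^7<t^9$ in absolute value. They therefore vanish. Setting $\pi(e_j):=\varphi(e_j)-\varphi(0)$, we deduce that $\varphi(w)=\varphi(0)+\pi(w)$ throughout the domain of $\varphi$, and that $\pi(\widetilde x)=x$.

Choose a subset of $X'$ with sum $\varphi(0)$, adjoin the two elements reserved at step $i_0$, and let $z$ be the sum of the lifts of all these elements. Then $z\in(s+2)R\subseteq2sR$. For $w\in rR\cap\ZZ^r\subseteq c'sR$, the point $\pi(z+w)$ is the sum of $\varphi(w)$ and the two reserved elements. This proves (1).

For (2), note that $X'_{i_1},\ldots,X'_{i_M}$ are disjoint subsets of $Y$. For $1\leq j\leq M$, the symmetric convex set $Z_j:=\sum_{x\in X'_{i_j}}[-1,1]\widetilde x$ lies in $sR$, and
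$$|Z_j\cap\ZZ^r|\geq|\FS(X'_{i_j})|\geq\tfrac12|\FS(X')|\geq\tfrac12|c'sR\cap\ZZ^r|\gg|sR\cap\ZZ^r|.$$
A proper subspace contains at most a $1/(2s+1)$ fraction of $sR\cap\ZZ^r$, so $Z_j\cap\ZZ^r$ spans $\RR^r$. By \eqref{eq:volume}, $\vol(Z_j)\gg\vol(sR)$. A symmetric convex subset of $[-1,1]^r$ that misses a point of norm $\lambda$ lies in a slab of width $2\lambda$ and so has volume $O_r(\lambda)$. After rescaling, this shows that $Z_j\supseteq c''sR$ for some $c''\gg1$. Hence $2Z\supseteq Z_1+\cdots+Z_M\supseteq c''MsR$, which gives (2).
\end{proof}

\subsection{Reducing to rank $d+1$}
As in \cite{CFP23,PZ24}, points well inside a zonotope can be rounded to subset sums, with the progression absorbing the error. This produces a convex body that avoids the kernel lattice of the projection. We then apply Khinchine's flatness theorem (see~\cite{KL88}): if a convex body in a space of dimension $j\geq1$ contains no point of a full-rank lattice $\Gamma$, then there is a nonzero linear functional $f$, with $f(\Gamma)\subseteq\ZZ$, that maps the body to an interval of length $O_j(1)$.

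\begin{proof}[Proof of \cref{prop:lift}]
Since $P(B)$ contains $d$ independent lattice vectors, $dP(B)$ contains a basis of $\ZZ^d$. By Cramer's rule, the coordinates of an element of $B$ in this basis are, up to sign, determinants of $d$ vectors in $dP(B)$. They are therefore $O(\vol P(B))$, which is $O(t^6)$ by \eqref{eq:volume}. So we may assume that $B\subseteq[-t^7,t^7]^d$.

Let $a$ be $\delta$-central, and put $X:=B\setminus\{a\}$. Since $0\in\ZZ a$, we have $X\cap-X=\emptyset$. Apply \cref{lem:model}, extend $\pi$ linearly to $\RR^r$, and define
$$\Pi\colon\RR^r\times\RR\to\RR^d,\qquad\Pi(w,q):=\pi(w)+qa.$$
Let $W:=\ker\Pi$ and $\Gamma:=W\cap\ZZ^{r+1}$. As $\Pi$ has integer entries, $\Gamma$ is a full-rank lattice in $W$. Also put
$$\mathcal C:=Z\times\RR\quad\text{and}\quad o:=\Big(\frac12\sum_{x\in Y}\widetilde x,\,0\Big).$$
Since $|B\setminus Y|\leq t^{1/2}\leq\delta t/2$, each nonzero functional $u$ on $\RR^d$ with $u(a)=0$ satisfies
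\begin{equation}\label{eq:central}
\sum_{x\in Y}u(x)_+\geq\frac{\delta t}{2}\|u\|>0.
\end{equation}
In particular, $Y\cup\{a\}$ spans $\RR^d$, and $\Pi$ is surjective.

We claim that $o+(1-\delta)\mathcal C$ meets $W$. If not, its image under $\Pi$ is a closed convex set (a polytope plus the line $\RR a$) that misses the origin, so some functional $u$ is negative on the image. This forces $u(a)=0$. The maximum of $u$ on the image is then
$$\frac12\sum_{x\in Y}u(x)+\frac{1-\delta}{2}\sum_{x\in Y}|u(x)|=\sum_{x\in Y}u(x)_+-\frac\delta2\sum_{x\in Y}|u(x)|,$$
which is nonnegative by \eqref{eq:central}. This contradiction proves the claim. Fix $p\in W\cap(o+(1-\delta)\mathcal C)$.

Next, we claim that $o+(1-\delta/2)\mathcal C$ misses $\Gamma$. Suppose that it contains $(w,q)\in\Gamma$. By \cref{lem:model}(2), we have $-z\in2sR\subseteq(\delta/2)Z$. Thus $w-z=\sum_{x\in Y}\theta_x\widetilde x$ for some $\theta\in[0,1]^Y$. Choose $\theta$ to be a vertex of the polytope of such representations, so that at most $r$ of its coordinates are fractional. With $S:=\{x:\theta_x=1\}$, we get
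$$w':=w-z-\sum_{x\in S}\widetilde x\in rR\cap\ZZ^r.$$
By \cref{lem:model}(1), the point $-qa=\pi(w)=\pi(z+w')+\sum_{x\in S}x$ is a sum of two or more distinct elements of $X$. This is impossible because $B$ is non-dividing.

Together, the claims show that $p+(\delta/2)(\mathcal C\cap W)$ contains no point of $\Gamma$. In particular, $W\neq\{0\}$. The set $\mathcal C\cap W$ is a convex body in $W$, since $Z$ is a convex body and $a\neq0$. The flatness theorem gives a nonzero functional $f$ on $W$ such that $f(\Gamma)\subseteq\ZZ$ and $|f|\ll\delta^{-1}$ on $\mathcal C\cap W$. By the Hahn--Banach theorem, applied to the seminorm with unit ball $\mathcal C$, we can extend $f$ to $\RR^{r+1}$ so that $|f|\ll\delta^{-1}$ on all of $\mathcal C$. Note that this forces $f(0,1)=0$.

The map $\Phi:=(\Pi,f)\colon\RR^{r+1}\to\RR^{d+1}$ is surjective, because $\Pi$ is surjective and $f$ does not vanish on $\ker\Pi$. Let $\Lambda:=\Phi(\ZZ^{r+1})$. The projection of $\Lambda$ to $\RR^d$ is a full-rank sublattice of $\ZZ^d$. The kernel of this projection is $\{0\}\times f(\Gamma)$, where $f(\Gamma)$ is a nonzero subgroup of $\ZZ$. Hence $\Lambda$ is a lattice of covolume at least $1$.

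Finally, set $B^\circ:=Y\cup\{a\}$, $y_a:=0$, and $y_x:=f(\widetilde x,0)$ for $x\in Y$. The points $(b,y_b)$ are the images under $\Phi$ of the integer vectors $(0,1)$ and $(\widetilde x,0)$, which span $\RR^{r+1}$. So they lie in $\Lambda$ and span $\RR^{d+1}$. Moreover,
$$\sum_{x\in Y}|y_x|=2\max_{\mathcal C}f\ll\delta^{-1}.$$
Since $t^{3/10}s\widetilde x\in Z$, we also have $|y_x|\ll(\delta t^{3/10}s)^{-1}\leq t^{-3/20}$, so $|y_x|\leq t^{-1/10}$ for large $t$.
\end{proof}

\section{Sets near the maximum}\label{sec:extremal}

We now set up the proof of \cref{thm:main}. For a positive integer $m$, define
$$K_d(m):=\max_{B\subseteq\ZZ^d}\frac{|B|^{\beta_d}}{L(B)}\quad\text{and}\quad K_d^+(m):=\max_{B\subseteq\ZZ^{d+1}}\frac{|B|^{\beta_d-1}}{L(B)},$$
where $B$ ranges over non-dividing sets with $1\leq|B|\leq m$. Both maxima are attained, since $L(B)$ is a positive integer. Both are at least $1/3$, as a single basis vector shows.

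\begin{proposition}\label{prop:compare}
For every $d\geq1$, we have $K_d(m)\ll K_d^+(m)$, uniformly in $m$.
\end{proposition}

\begin{proof}[Proof of \cref{thm:main}, assuming \cref{prop:compare}]
If $d\geq4$, then $\beta_d-1\leq1$, so the trivial bound $|B|\leq L(B)$ gives $K_d^+(m)\leq1$. Thus $K_d(m)\ll1$. If $d\leq3$, then $\beta_d-1=\beta_{d+1}$, so $K_d^+(m)=K_{d+1}(m)$. Thus $K_1(m)\ll K_2(m)\ll K_3(m)\ll K_4(m)\ll1$.
\end{proof}

We prove \cref{prop:compare} by induction on $d$. For the rest of this section and the next, fix $d$ and $m$, and write
$$\beta:=\beta_d,\qquad K:=K_d(m),\qquad K^+:=K_d^+(m),\qquad T:=K/K^+.$$
We assume that $T$ is sufficiently large in terms of $d$ and seek a contradiction. If $d\geq2$, then the induction hypothesis and the inequality $\beta_{d-1}-1\leq\beta_d$ give
\begin{equation}\label{eq:induction}
K_{d-1}(m)\ll K_{d-1}^+(m)\leq K.
\end{equation}
Fix $\gamma=\gamma(d)\in(0,1/10]$, chosen so that $\beta_d/\beta_{d-1}\leq1-\gamma$ if $d\geq2$.

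For $0<\kappa\leq1$, call a non-dividing set $B\subseteq\ZZ^d$ \emph{$\kappa$-extremal} if $1\leq|B|\leq m$ and $|B|^\beta\geq\kappa KL(B)$. In the next two lemmas, implied constants may depend on $\kappa$, and $T$ is also large in terms of $\kappa$. We will use only $\kappa=1$ and one other value, which depends only on $d$.

\subsection{Ruling out concentration}
By the definition of $K$, a nearly extremal set cannot have many elements in a small region.

\begin{lemma}\label{lem:regular}
Let $B$ be a $\kappa$-extremal set of size $t$. Then the following hold.
\begin{enumerate}
\item We have $t\gg T^{1/5}$ and $L(B)\leq t^6$.
\item Each proper subspace contains $O(t^{1-\gamma})$ elements of $B$. In particular, $B$ spans $\RR^d$, and $K\vol P(B)\asymp t^\beta$.
\item Each symmetric convex body $\Omega$ contains $O(t^{1-\gamma}+(K\vol\Omega)^{1/\beta})$ elements of $B$.
\end{enumerate}
\end{lemma}

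\begin{proof}
Part (1) follows from $t^5\geq\kappa KL(B)$ and $K\geq T/3$. The first assertion of (2) is trivial for $d=1$. For $d\geq2$, a nonempty subset $B'\subseteq B$ that does not span lies in a rational hyperplane, whose lattice points form a copy of $\ZZ^{d-1}$. So \eqref{eq:induction} gives
$$|B'|^{\beta_{d-1}}\leq K_{d-1}(m)L(B')\ll KL(B)\ll t^\beta.$$
As $t$ is large, it follows that $B$ spans, and \eqref{eq:volume} gives $K\vol P(B)\asymp KL(B)\asymp t^\beta$. For (3), we may assume by (2) that $B\cap\Omega$ spans. Then $|B\cap\Omega|^\beta\leq KL(B\cap\Omega)\ll K\vol\Omega$ by \eqref{eq:volume}.
\end{proof}

\subsection{Approximate convexity}
An \emph{$\varepsilon$-support} of $B$ at $a\in B$ is a nonzero linear functional $u$ that vanishes at $a$ and is positive on at most $\varepsilon|B|$ elements of $B$. The next lemma provides supports at all elements of a nearly extremal set. Its second part says that the supports must be very accurate if a much smaller subset is still nearly extremal. This is what will make the errors summable in \cref{sec:iteration}.

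\begin{lemma}\label{lem:convex}
Let $B$ be a $\kappa$-extremal set of size $t$. There are a real $\delta$ with $t^{-1/4}\leq\delta\ll T^{-1/20}$ and a subset $B^*\subseteq B$ with $|B^*|\geq(1-\delta)t$ such that the following hold.
\begin{enumerate}
\item The set $B$ has an $O(\delta^\gamma)$-support at each of its elements.
\item Either $\delta=t^{-1/4}$, or every $\kappa$-extremal set $B'\subseteq B^*$ with $|B'|\geq t^{0.99}$ satisfies
$$\delta^2\ll\frac{|B'|}{Tt}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $B$ has no $t^{-1/4}$-central element, take $\delta:=t^{-1/4}$ and $B^*:=B$. Then $\delta\ll T^{-1/20}$ by \cref{lem:regular}(1), and (2) holds.

Otherwise, let $\delta\leq1$ be maximal such that $B$ has a $\delta$-central element, and apply \cref{prop:lift}. For $B'\subseteq B^\circ$, write $\widetilde{B'}:=\{(b,y_b):b\in B'\}$. This is a non-dividing subset of $\Lambda$, because a forbidden relation would project to one in $B$. Since $\widetilde{B^\circ}$ spans $\RR^{d+1}$ and lies in $P(B)\times[-t^{-1/10},t^{-1/10}]$, we obtain from \eqref{eq:volume} that
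$$L_\Lambda(\widetilde{B^\circ})\ll t^{-1/10}\vol P(B)\ll t^{\beta-1/10}/K.$$
If $\widetilde{B'}$ does not span $\RR^{d+1}$, then it lies in a hyperplane that meets $\Lambda$ in a copy of $\ZZ^d$. In that case $|B'|^\beta\leq KL_\Lambda(\widetilde{B^\circ})\ll t^{\beta-1/10}$, so $|B'|\ll t^{0.98}$. Hence $\widetilde{B'}$ spans whenever $|B'|\geq t^{0.99}$.

Let $B^*$ consist of the $b\in B^\circ$ with $|y_b|\leq C/(\delta^2t)$, where $C=C(d)$ is large. By Markov's inequality, $|B\setminus B^*|\leq\delta t/4+t^{1/2}\leq\delta t/2$. For any $B'\subseteq B^*$ with $|B'|\geq t^{0.99}$, both $\widetilde{B'}$ and $B'$ span their ambient spaces. The definition of $K^+$ and \eqref{eq:volume} therefore give
\begin{equation}\label{eq:thin}
|B'|^{\beta-1}\leq K^+L_\Lambda(\widetilde{B'})\ll\frac{K^+\vol P(B')}{\delta^2t}\ll\frac{K^+L(B')}{\delta^2t}.
\end{equation}
If $B'$ is $\kappa$-extremal, then $L(B')\ll|B'|^\beta/K$, and (2) follows. We may also take $B'=B^*$ in \eqref{eq:thin}. Since $|B^*|\geq t/2$ and $L(B^*)\leq L(B)\ll t^\beta/K$, this yields $\delta^2\ll1/T$.

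It remains to prove (1). In both cases $2\delta<1$, so no element is $2\delta$-central. Thus for each $a\in B$ there is a functional $u$ with $u(a)=0$, $\|u\|=1$, and $\sum_bu(b)_+<2\delta t$. At most $2\sqrt\delta\,t$ elements have $u(b)>\sqrt\delta$. The other elements with $u(b)>0$ lie in
$$\Omega:=P(B)\cap\{|u|\leq\sqrt\delta\}.$$
Among the sections of $P(B)$ by level sets of $u$, the central one is largest, by Brunn's theorem. Also, $P(B)$ contains a double cone over this section with apexes at $u=\pm1$. Therefore $\vol\Omega\leq d\sqrt\delta\vol P(B)$, and \cref{lem:regular} gives
$$|B\cap\Omega|\ll t^{1-\gamma}+\delta^{1/(2\beta)}t\ll\delta^\gamma t.$$
So $u$ is an $O(\delta^\gamma)$-support at $a$.
\end{proof}

In low dimensions, the existence of these supports is already contradictory.

\begin{proof}[Proof of \cref{prop:compare} for $d\leq2$]
Apply \cref{lem:convex} to a $1$-extremal set $B$ of size $t$. If $d=1$, then no nonzero functional vanishes at an element of $B$, a contradiction.

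If $d=2$, then some open half-plane bounded by a line through the origin contains at least $t/2$ elements of $B$. Order these by angle, and let $a$ be a median. Each closed half-plane bounded by $\RR a$ contains at least $t/4$ elements of $B$, while $\RR a$ contains only $O(t^{1-\gamma})$. So $B$ has no $\frac15$-support at $a$. This contradicts \cref{lem:convex} when $T$ is large.
\end{proof}

\section{Passing to smaller scales}\label{sec:iteration}

We now assume that $d\geq3$ and write $k:=d-2$, so that $k\beta=d$. Here is the plan.

After a central projection, a positive proportion of an extremal set lies near the graph of a convex function on $\RR^k$. Each element then has a position $x\in\RR^k$ and a slope $p\in\RR^k$. If $x+p$ is confined to a cube of side $\lambda$, then the elements are essentially confined to a region of volume $O(\lambda^{k+2})$. (This parametrization is due to Minty~\cite{Min62}; Dudley~\cite{Dud74} used a similar one to approximate convex bodies.) Halving the cube and keeping the most popular of the $2^k$ subcubes preserves near-extremality, with no constant-factor loss.

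Each halving makes the supports relatively less accurate, so at every step we replace them with new ones from \cref{lem:convex}. We will show that this barely moves the points $x+p$. By \cref{lem:convex}(2), the accumulated error stays small however many steps are taken. The process therefore never stops, which is absurd for a finite set.

\subsection{Comparing supports}
The following lemma is a discrete form of the fact that a convex surface has a unique normal at most of its points. It is independent of the rest of our setup.

\begin{lemma}\label{lem:normals}
Let $\ell\geq2$ and $C\geq1$, and let $\sigma>0$ be sufficiently small in terms of $\ell,C$. Let $\xi_1,\ldots,\xi_t$ be points, counted with multiplicity, in a ball of radius $C$ in $\RR^\ell$. Suppose that each translate $\Omega$ of a symmetric convex body contains at most
$$C\big(\sigma+(\vol\Omega)^{(\ell-1)/(\ell+1)}\big)t$$
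of these points. For each $i$, let $u_i,v_i$ be unit vectors such that each of the half-spaces $\{\xi:u_i\cdot(\xi-\xi_i)>0\}$ and $\{\xi:v_i\cdot(\xi-\xi_i)>0\}$ contains at most $\sigma t$ of the points. Put $\eta:=\sigma^{1/\ell^3}$. Then $|u_i-v_i|\leq\eta$ for all but $O_{\ell,C}(\eta t)$ indices $i$.
\end{lemma}

\begin{proof}
Implied constants in this proof depend on $\ell,C$. If $|u_i+v_i|\leq\eta$, then all but $2\sigma t$ of the points satisfy $-2C\eta\leq u_i\cdot(\xi-\xi_i)\leq0$. These points lie in a box of volume $O(\eta)$, contrary to the hypothesis when $\sigma$ is small. So $|u_i+v_i|>\eta$ for all $i$.

Partition the indices with $|u_i-v_i|>\eta$ into $O(\eta^{-2\ell})$ classes, so that $|u_i-u_j|\leq\eta/10$ and $|v_i-v_j|\leq\eta/10$ within each class. Fix a class, let $(u,v)$ be one of its pairs of vectors, and let $E:=\{u,v\}^\perp$. This subspace has dimension $\ell-2$.

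Call two indices \emph{compatible} if neither point lies in either of the half-spaces attached to the other. Let $i,j$ be compatible indices in our class, and put $w:=\xi_j-\xi_i$. Then $u_i\cdot w\leq0\leq u_j\cdot w$, so $|u\cdot w|\leq\eta|w|/10$. The same holds for $v$. The vectors $u+v$ and $u-v$ are orthogonal and have length greater than $\eta$, so the component of $w$ along each of them has length at most $|w|/5$. Consequently, the projection of $w$ to $E$ has length at least $|w|/2$.

Define $\tau$ by $\tau^{\ell(\ell-1)/(\ell+1)}=\sigma$. Split the class into $O(\tau^{-(\ell-2)})$ groups, so that the projections to $E$ of the points in each group form a set of diameter at most $\tau$. A nonempty group $S$ contains at most $2\sigma t|S|$ incompatible pairs, so some $i\in S$ is incompatible with at most $4\sigma t$ members of $S$. All the other members have their points in the ball of radius $2\tau$ about $\xi_i$, which contains $O(\sigma t)$ points. Thus $|S|\ll\sigma t$. Summing over groups and classes bounds the number of exceptional indices by a constant times
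\[
\eta^{-2\ell}\tau^{-(\ell-2)}\sigma t=\sigma^{-2/\ell^2+2/(\ell(\ell-1))}t\leq\eta t.\qedhere
\]
\end{proof}

\subsection{Finding a convex patch}
Fix a $1$-extremal set $A$, and write $N:=|A|$. By John's theorem, there are linear coordinates on $\RR^d$ in which $P(A)$ lies in the unit ball and contains the ball of radius $d^{-1/2}$. We work in these coordinates, but we continue to normalize $\vol$ on $\RR^d$ so that the original lattice has covolume $1$. By \cref{lem:regular}(2), $K\vol$ is within a constant factor of $N^\beta$ times Lebesgue measure in the new coordinates.

By \cref{lem:convex}, $A$ has an $O(T^{-\gamma/20})$-support at each $b\in A$. Represent it by a unit vector $u_b$ orthogonal to $b$. By pigeonholing, there is a subset $A_0\subseteq A$ of size $\gg N$ on which the pairs $(b/|b|,u_b)$ are all within $1/10$ of a fixed orthonormal pair. After a rotation, that pair is $(e_d,-e_{d-1})$. Each $b\in A_0$ can now be written as
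$$b=w_b\cdot(x_b,z_b,1),\quad\text{where }0<w_b\leq1,\quad x_b\in\RR^k,\quad|x_b|\leq1/9,\quad z_b\in\RR.$$
Distinct elements may have the same pair $(x_b,z_b)$; we always count elements.

Suppose that $\Omega\subseteq\RR^{d-1}$ is a convex body with center of symmetry $\omega$. The elements $b\in A_0$ with $(x_b,z_b)\in\Omega$ lie in the symmetric convex body $\Omega^\sharp:=[-1,1](\omega,1)+(\Omega-\omega)\times\{0\}$, and
\begin{equation}\label{eq:cone}
K\vol(\Omega^\sharp)\ll N^\beta\vol_{d-1}(\Omega).
\end{equation}

Let $B\subseteq A_0$ be a nonempty set equipped with \emph{slopes} $p_b\in\RR^k$ for $b\in B$. Say that $b'$ is \emph{below} $b$ if $z_{b'}<z_b+p_b\cdot(x_{b'}-x_b)$. We call $B$ a \emph{$(\lambda,\varepsilon)$-patch} if the following conditions hold.
\begin{enumerate}[label=(P\arabic*)]
\item The points $x_b+p_b$ for $b\in B$ lie in an axis-parallel cube of side $\lambda$.
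\item For each $b\in B$, at most $\varepsilon|B|$ elements of $B$ are below $b$.
\item There is some $a\in B$ such that every $b\in B$ satisfies
$$|x_b-x_a|\leq\sqrt k\lambda,\qquad|p_b-p_a|\leq\sqrt k\lambda,\qquad0\leq z_b-z_a-p_a\cdot(x_b-x_a)\leq k\lambda^2.$$
\end{enumerate}
The third condition nearly follows from the first two.

\begin{lemma}\label{lem:trim}
If $B$ satisfies \textup{(P1)} and \textup{(P2)} with $\varepsilon\leq1/4$, then $B$ contains a $(\lambda,2\varepsilon)$-patch of size at least $(1-2\varepsilon)|B|$.
\end{lemma}

\begin{proof}
There are at most $\varepsilon|B|^2$ pairs $(b,b')$ with $b'$ below $b$, so some $a\in B$ belongs to at most $2\varepsilon|B|$ of them. Delete the other members of those pairs. At least half of $B$ remains, so (P2) holds with $2\varepsilon$. For each remaining $b$, neither of $a,b$ is below the other, and hence
$$0\leq z_b-z_a-p_a\cdot(x_b-x_a)\leq(p_b-p_a)\cdot(x_b-x_a).$$
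As the last inner product is nonnegative, we have
$$|x_b-x_a|^2+|p_b-p_a|^2\leq|(x_b+p_b)-(x_a+p_a)|^2\leq k\lambda^2.$$
These two displays give (P3).
\end{proof}

The \emph{density} of a $(\lambda,\varepsilon)$-patch $B$ is $|B|/(N\lambda^k)$. By (P3), the points $(x_b,z_b)$ lie in a parallelepiped of volume $O(\lambda^d)$. So if $B$ spans $\RR^d$, then \eqref{eq:volume} and \eqref{eq:cone} give
\begin{equation}\label{eq:density}
|B|^\beta\leq KL(B)\leq C_0(N\lambda^k)^\beta
\end{equation}
for some $C_0=C_0(d)\geq1$.

For $b\in A_0$, the function $(x,z)\mapsto u_b\cdot(x,z,1)$ is a positive multiple of $z_b+p_b\cdot(x-x_b)-z$ for some $p_b$ with $|p_b|\leq1/9$. With these slopes, $A_0$ satisfies (P1) with $\lambda=1$ and (P2) with $\varepsilon\ll T^{-\gamma/20}$. \cref{lem:trim} gives a $(1,\varepsilon_0)$-patch $B_0$, with $\varepsilon_0\ll T^{-\gamma/20}$, whose density is at least $2\rho_0$ for some $\rho_0=\rho_0(d)\in(0,1)$. This patch spans $\RR^d$, by \cref{lem:regular}(2) applied to $A$.

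Call a patch \emph{good} if it spans $\RR^d$ and has density at least $\rho_0$. By \eqref{eq:density}, every good $(\lambda,\varepsilon)$-patch has size $\asymp N\lambda^k$ and is $\kappa$-extremal for
$$\kappa:=\rho_0^\beta/C_0.$$
We use this value of $\kappa$ from now on. It depends only on $d$, since $\rho_0$ and $C_0$ were obtained using only the case $\kappa=1$ of \cref{lem:regular,lem:convex}.

\subsection{Halving step}
We can now halve the scale of a good patch while almost preserving its density.

\begin{lemma}\label{lem:halve}
Let $B$ be a good $(\lambda,\varepsilon)$-patch, and let $\delta$ and $B^*$ be given by \cref{lem:convex}. Suppose that $\eta:=(\varepsilon+\delta^\gamma)^{1/d^3}$ is sufficiently small in terms of $d$. Then, for a suitable choice of new slopes, $B^*$ contains a $(\lambda',\varepsilon')$-patch $B'$ that spans $\RR^d$, where
$$\lambda'=(1/2+O(\eta))\lambda,\qquad\varepsilon'\ll\delta^\gamma,\qquad|B'|\geq(1-O(\eta))2^{-k}|B|.$$
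In particular, the density of $B'$ is at least $1-O(\eta)$ times that of $B$.
\end{lemma}

\begin{proof}
Write $t:=|B|$, and let $a$ be as in (P3). Let $\xi_b$ be the image of $(x_b,z_b)$ under the affine map
$$(x,z)\mapsto\left(\frac{x-x_a}{\lambda},\ \frac{z-z_a-p_a\cdot(x-x_a)}{\lambda^2}\right).$$
This map multiplies volumes by $\lambda^{-d}$, and $|\xi_b|\ll1$ for all $b\in B$. It sends the half-space below a hyperplane of slope $p$ to the half-space below a hyperplane of slope $(p-p_a)/\lambda$.

We will apply \cref{lem:normals} with $\ell:=d-1$ and $\sigma:=\varepsilon+C\delta^\gamma$, where $C=C(d)$ is large. Note that $(\ell-1)/(\ell+1)=1/\beta$. By \cref{lem:regular}(3) and \eqref{eq:cone}, the number of points $\xi_b$ in a translate $\Omega$ of a symmetric convex body is
$$\ll t^{1-\gamma}+N\lambda^k(\vol_{d-1}\Omega)^{1/\beta}\ll\big(\sigma+(\vol_{d-1}\Omega)^{1/\beta}\big)t.$$

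It remains to specify the two families of half-spaces. The first comes from (P2). Its normal at $\xi_b$ is the unit vector in the direction $(q_b,-1)$, where $q_b:=(p_b-p_a)/\lambda$ satisfies $|q_b|\leq\sqrt k$. For the second, take the $O(\delta^\gamma)$-support of $B$ at $b$ given by \cref{lem:convex}(1). Its restriction to the points $(x,z,1)$ is a nonconstant affine function that vanishes at $(x_b,z_b)$. In the rescaled coordinates, this function is a positive multiple of $v_b\cdot(\xi-\xi_b)$ for a unit vector $v_b$. Since all the factors $w_{b'}$ are positive, it is positive at no more than $C\delta^\gamma t$ of the points $\xi_{b'}$.

By \cref{lem:normals}, the two normals are within $O(\eta)$ of each other for all but $O(\eta t)$ elements $b$. For such $b$, the vector $v_b$ is a positive multiple of $(q_b',-1)$ for some $q_b'$ with $|q_b'-q_b|\ll\eta$. Give $b$ the new slope $p_b':=p_a+\lambda q_b'$. Then $|p_b'-p_b|\ll\eta\lambda$, and at most $C\delta^\gamma t$ elements of $B$ are below $b$ with respect to the new slope.

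Discard the exceptional elements and those outside $B^*$. This leaves $(1-O(\eta))t$ elements, whose points $x_b+p_b'$ lie in a cube of side $(1+O(\eta))\lambda$. Split this cube into $2^k$ equal subcubes, keep the elements in the most popular one, and apply \cref{lem:trim}. The resulting patch $B'$ has the stated parameters. Since $|B'|\gg t$, it spans $\RR^d$ by \cref{lem:regular}(2) applied to $B$.
\end{proof}

\subsection{Summing the errors}
It remains to iterate \cref{lem:halve}.

\begin{proof}[Proof of \cref{prop:compare} for $d\geq3$]
We construct an infinite sequence of good $(\lambda_j,\varepsilon_j)$-patches $B_j$, starting from $B_0$ with $\lambda_0=1$. Write $t_j:=|B_j|$, let $\delta_j$ and $B_j^*$ be given by \cref{lem:convex} for $B_j$, and put $\eta_j:=(\varepsilon_j+\delta_j^\gamma)^{1/d^3}$. Each $B_{j+1}\subseteq B_j^*$ will come from \cref{lem:halve} and satisfy
\begin{equation}\label{eq:step}
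\lambda_{j+1}\leq\tfrac23\lambda_j\quad\text{and}\quad t_{j+1}\geq2^{-k-1}t_j.
\end{equation}

Suppose that $B_0,\ldots,B_J$ have been constructed. All implied constants below are independent of $J$. For $0\leq j\leq J$, put $\theta_j:=T^{-1}(2/3)^{J-j}$. We have $t_j\asymp N\lambda_j^k$, and $t_J\gg T^{1/5}$ by \cref{lem:regular}(1). Hence
\begin{equation}\label{eq:theta}
\frac{t_J}{Tt_j}\ll\theta_j\quad\text{and}\quad\frac1{t_j}\ll\theta_j^{1/5}.
\end{equation}

We claim that
\begin{equation}\label{eq:delta}
\delta_j\ll\theta_j^{1/1000}\quad\text{for all }0\leq j\leq J.
\end{equation}
For $j=J$, this follows from $\delta_J\ll T^{-1/20}$. If $\delta_j=t_j^{-1/4}$, it follows from \eqref{eq:theta}. In the remaining case, let $i\leq J$ be the largest index with $t_i\geq t_j^{0.99}$. Since $j<J$ and $t_j$ is large, \eqref{eq:step} shows that $i>j$. Thus $B_i$ is a $\kappa$-extremal subset of $B_j^*$, and \cref{lem:convex}(2) gives $\delta_j^2\ll t_i/(Tt_j)$. If $i=J$, this is $O(\theta_j)$. If $i<J$, then $t_i\ll t_{i+1}<t_j^{0.99}$, so $\delta_j^2\ll t_j^{-0.01}\ll\theta_j^{1/500}$. This proves \eqref{eq:delta}.

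Recall that $\varepsilon_0\ll T^{-\gamma/20}$ and that $\varepsilon_j\ll\delta_{j-1}^\gamma$ for $j\geq1$. Summing a geometric series, we deduce from \eqref{eq:delta} that
$$\sum_{j=0}^J\eta_j\ll T^{-\gamma/(1000d^3)}.$$
Since $T$ is large, \cref{lem:halve} applies to $B_J$ and produces a spanning patch $B_{J+1}$ satisfying \eqref{eq:step}. Its density is at least
$$2\rho_0\prod_{j=0}^J(1-O(\eta_j))\geq\rho_0,$$
so it is good, and the construction continues.

We now have $1\leq t_j\ll N(2/3)^{jk}$ for every $j$, which is impossible. Hence $T$ is bounded in terms of $d$.
\end{proof}

This completes the proof of \cref{thm:main}, and with it the proofs of \cref{thm:averaging,thm:dividing}.

\section{Further directions}\label{sec:open}

Two natural questions remain open.

\subsection{Leading constants}
Do $h(n)/n^{1/4}$ and $g(n)/n^{1/5}$ converge? Our constants depend on the rank bound in \cref{thm:CFP}, through the flatness theorem, and they are surely far from optimal. It would already be interesting to know whether convex curves or convex surfaces give the better constant for $h(n)$.

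\subsection{Stability}
Pham and Zakharov~\cite{PZ24} also asked about the structure of the largest non-averaging sets. \cref{thm:averaging} suggests the following formulation. If $A\subseteq[n]$ is non-averaging and $|A|\geq cn^{1/4}$, must a subset of $A$ of size $\gg_c|A|$ be an injective affine image of a set of lattice points in convex position, contained in a box of volume $O_c(|A|^3)$ in $\ZZ^2$ or of volume $O_c(|A|^2)$ in $\ZZ^3$? Our arguments produce lifts and approximate supports, but they do not yield exact convex position.

\begin{thebibliography}{ELRSS99}

\bibitem[Abb80]{Abb80} H. L. Abbott, Extremal problems on non-averaging and non-dividing sets. \emph{Pacific J. Math.}, {\bf 91} (1980), 1--12.

\bibitem[And63]{And63} G. E. Andrews, A lower bound for the volume of strictly convex bodies with many boundary lattice points. \emph{Trans. Amer. Math. Soc.}, {\bf 106} (1963), 270--279.

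\bibitem[Blo]{Blo} T. F. Bloom, Erd\H{o}s problems. \url{https://www.erdosproblems.com}.

\bibitem[Bos89]{Bos89} \'A. P. Bosznay, On the lower estimation of non-averaging sets. \emph{Acta Math. Hungar.}, {\bf 53} (1989), 155--157.

\bibitem[CDK26]{CDK26} R. Carpenter, C. Defant, and N. Kravitz, Sets with few subset sums. Preprint arXiv:2605.05498 (2026).

\bibitem[CFP21]{CFP21} D. Conlon, J. Fox, and H. T. Pham, Subset sums, completeness and colorings. arXiv:2104.14766 (2021).

\bibitem[CFP23]{CFP23} D. Conlon, J. Fox, and H. T. Pham, Homogeneous structures in subset sums and non-averaging sets. arXiv:2311.01416 (2023).

\bibitem[Dud74]{Dud74} R. M. Dudley, Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory}, {\bf 10} (1974), 227--236.

\bibitem[ELRSS99]{ELRSS99} P. Erd\H{o}s, V. Lev, G. Rauzy, C. S\'andor, and A. S\'ark\"ozy, Greedy algorithm, arithmetic progressions, subset sums and divisibility. \emph{Discrete Math.}, {\bf 200} (1999), 119--135.

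\bibitem[ES90]{ES90} P. Erd\H{o}s and A. S\'ark\"ozy, On a problem of Straus. In \emph{Disorder in Physical Systems}, Oxford Univ. Press (1990), 55--66.

\bibitem[ES70]{ES70} P. Erd\H{o}s and E. G. Straus, Nonaveraging sets II. In \emph{Combinatorial Theory and its Applications II}, North-Holland (1970), 405--411.

\bibitem[KL88]{KL88} R. Kannan and L. Lov\'asz, Covering minima and lattice-point-free convex bodies. \emph{Ann. of Math.}, {\bf 128} (1988), 577--602.

\bibitem[Min62]{Min62} G. J. Minty, Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.}, {\bf 29} (1962), 341--346.

\bibitem[PZ24]{PZ24} H. T. Pham and D. Zakharov, Sharp bound for the Erd\H{o}s--Straus non-averaging set problem. arXiv:2410.14624 (2024).

\bibitem[Str71]{Str71} E. G. Straus, Nonaveraging sets. In \emph{Combinatorics}, Proc. Sympos. Pure Math., vol. 19, Amer. Math. Soc. (1971), 215--222.

\bibitem[TV06]{TV06} T. Tao and V. Vu, \emph{Additive Combinatorics}. Cambridge University Press (2006).

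\end{thebibliography}
\end{document}
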